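\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\osc}{\mathcal{O}}
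\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\Iso}{\mathrm{I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\g}[2]{\langle #1,#2\rangle}
\newcommand{\ext}{{\textstyle\bigwedge^2}}

\begin{document}
\title{The structure and homogeneity of parallel submanifolds of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be an arbitrary Riemannian symmetric space and $f:M\to N$ a parallel isometric immersion of a complete, simply connected manifold. We show that $f$ is a direct product map followed by a totally geodesic immersion. Each factor of the product is an extrinsically symmetric immersion, a circle, a particular 2-sphere in $\Gtwo/\SO(4)$, or a member of an explicit family of flat planes in products of complex projective planes. This classifies parallel submanifolds in every rank, in terms of the totally geodesic submanifolds and the known list of symmetric submanifolds. In particular, the sphere in $\Gtwo/\SO(4)$ is the only full, complete parallel submanifold of dimension at least two in a simply connected irreducible symmetric space which is not extrinsically symmetric. We then determine exactly when $f(M)$ is a homogeneous submanifold. This extends a theorem of Jentsch, who assumed that $N$ is of compact or non-compact type and that $M$ has no factor of dimension one or two, to all $M$ and $N$.
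\end{abstract}

\section{Introduction}
Let $N$ be a Riemannian symmetric space and $f:M\to N$ an isometric immersion with second fundamental form $h$ and shape operator $S$. The \emph{first normal space} at a point is the linear span of the values of $h$. Its sum with the tangent space is the \emph{(second) osculating space}.

\begin{definition}
\begin{enumerate}
\item $f$ is \emph{parallel} if $h$ is parallel with respect to the Levi Civita connection $\nabla^M$ and the normal connection $\nabla^\bot$.
\item $f$ is \emph{symmetric} if $M$ is a symmetric space and, for each $p\in M$ with geodesic symmetry $s_p$, there is an isometry $t_p$ of $N$ with $t_p\circ f=f\circ s_p$ whose differential is the identity on the normal space at $p$.
\item $f$ is \emph{full} if $f(M)$ lies in no proper totally geodesic submanifold. It is \emph{1-full} if its osculating spaces are the whole tangent spaces of $N$.
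\end{enumerate}
\end{definition}

Symmetric immersions are parallel. They have been classified by Ferus, Naitoh and others; see \cite{F1,F2,N2,BENT} and the account in \cite[Ch.~9]{BCO}. Further parallel immersions arise by forming direct products and by composing with totally geodesic immersions. In dimension one there are many more.

\begin{example}[Circles, see \cite{NY}]\label{ex:circle}
Let $x,\xi\in T_oN$ be orthogonal, with $|x|=1$ and $\xi\neq0$. The solution $c:\R\to N$ of $\nabla_t\nabla_t\dot c=-|\xi|^2\dot c$ with $\dot c(0)=x$ and $\nabla_t\dot c(0)=\xi$ is a parallel immersion, called a \emph{circle}. If $N$ is irreducible of higher rank, then some circles are not orbits of one-parameter groups of isometries \cite{MT}.
\end{example}

In several situations, a complete parallel submanifold of dimension at least two is known to be a symmetric submanifold of a totally geodesic one. This holds if $N$ has rank one (see \cite{N1,T1} and \cite[Ch.~9]{BCO}). It holds for K\"ahler submanifolds of Hermitian and of quaternionic K\"ahler symmetric spaces \cite{T2,ADM}. It also holds in the Grassmannian of oriented real 2-planes and in its dual, by a case by case analysis of Jentsch \cite{J4}, who asks there what happens in the other spaces of rank two.

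For general $N$, the strongest results known to us concern homogeneity. Suppose that $N$ is of compact or non-compact type, and that $M$ is a product of simply connected irreducible symmetric spaces of dimension at least three. The Main Theorem of \cite{J3}, which builds on \cite{J1,J2}, says that $f(M)$ is then homogeneous if and only if no factor of $M$ is mapped into a flat of $N$.

In this article we determine the structure of all parallel immersions, and we deduce a homogeneity criterion which needs no hypothesis on $M$ or $N$. Besides symmetric immersions and circles, exactly two further kinds of building blocks occur.

\begin{example}[The principal sphere]\label{ex:G2}
Let $E_i,F_i,H_i=[E_i,F_i]$ $(i=1,2)$ be Chevalley generators of the complex Lie algebra of type $\Gtwo$, numbered so that $[H_1,E_2]=-3E_2$ and $[H_2,E_1]=-E_1$. The conjugation $\bar E_i=-F_i$ defines the compact real form. The involution which fixes $E_2,F_2$ and changes the sign of $E_1,F_1$ defines the 8-dimensional symmetric space $\Gtwo/\SO(4)$. The elements
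\[
\sqrt6\,E_1+\sqrt{10}\,E_2\quad\text{and}\quad\sqrt6\,F_1+\sqrt{10}\,F_2
\]
generate a principal $\fsl_2$ (cf.~\cite{Ko}) which is stable under conjugation. The orbit of the corresponding compact subgroup through the origin is a surface. We call its universal covering $\mathrm S^2\to\Gtwo/\SO(4)$ the \emph{principal sphere}.
\end{example}

\begin{example}[Clifford planes]\label{ex:Clifford}
Put $\varepsilon:=e^{2\pi\ii/3}$. The map
\[
\phi:\C\to\CP^2,\qquad z\mapsto\big[e^{\ii\,\mathrm{Re}(z)}:e^{\ii\,\mathrm{Re}(\varepsilon z)}:e^{\ii\,\mathrm{Re}(\varepsilon^2z)}\big]
\]
covers the Clifford torus. Choose $n\geq1$ complex numbers $\theta_1,\dots,\theta_n$ of modulus one whose sixth powers are pairwise distinct. Equip each of $n$ copies of $\CP^2$ with an arbitrary positive multiple of the Fubini--Study metric. We call
\[
\C\to\CP^2\times\dots\times\CP^2,\qquad z\mapsto\big(\phi(\theta_1z),\dots,\phi(\theta_nz)\big),
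\]
with the induced flat metric on $\C$, a \emph{Clifford plane of order $n$}.
\end{example}

We will see that both examples are full and parallel, with 4-dimensional osculating spaces. A full symmetric submanifold of a simply connected symmetric space is 1-full \cite[Thm.~1]{J1}. So neither the principal sphere nor a Clifford plane of order $n\geq2$ is symmetric in any totally geodesic submanifold. In particular, the theorem of \cite{J4} does not carry over to all spaces of rank two. We do not claim that these surfaces are new as maps (for harmonic maps into $\Gtwo/\SO(4)$ see \cite{SW}), but we have not seen them described as parallel submanifolds.

\subsection*{This article is organized as follows:}
Section~\ref{se:overview} fixes the notation and states the results. The main ones are the classification (Thm.~\ref{th:main}) and the homogeneity criterion (Thm.~\ref{th:homogeneous}). Sections~\ref{se:3}--\ref{se:6} contain the proofs. Three elementary facts about symmetric spaces are collected in the appendix.

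\section{Overview}\label{se:overview}
\textbf{\boldmath From now on, $N$ is any Riemannian symmetric space, $M$ is complete and simply connected, and $f:M\to N$ is a parallel isometric immersion.} Then $M$ is a symmetric space. These assumptions on $M$ are harmless, because every connected parallel submanifold is an open part of the image of such an immersion \cite[Thm.~7]{JR}.

We fix $p\in M$ and put $o:=f(p)$ and $\fp:=T_oN$. Let $R$ be the curvature tensor of $N$ at $o$. A subspace $F\subset\fp$ is \emph{curvature invariant} if $R(F,F)F\subset F$. We write $W\subset\fp$ for the tangent space, $U$ for the first normal space and $V:=W\oplus U$ for the osculating space of $f$ at $p$. The osculating spaces form a vector bundle $\osc f$ over $M$.

Let $\sigma\in\mathrm O(V)$ be $-\Id$ on $W$ and $\Id$ on $U$. An endomorphism of $V$ is \emph{even} or \emph{odd} if it commutes or anticommutes with $\sigma$, respectively. For $x\in W$ we define an odd element $\bh_x\in\so(V)$ by
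\[
\bh_x(y+\xi):=h(x,y)-S_\xi x\qquad(y\in W,\ \xi\in U).
\]

\subsection{The canonical splitting}
Let $L\subset\SO(V)$ be the group generated by the $\exp(\bh_x)$, $x\in W$. It is the connected Lie subgroup whose Lie algebra $\fl$ is generated by the $\bh_x$. We call $f$ \emph{indecomposable} if $h\neq0$ and $L$ acts irreducibly on $V$.

\begin{theorem}\label{th:splitting}
Up to order, there is a unique orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_k$ in which $V_0$ is the fixed space of $L$ and $V_1,\dots,V_k$ are irreducible $L$-modules. There are simply connected symmetric spaces $M_i,N_i$, full parallel isometric immersions $f_i:M_i\to N_i$ with osculating spaces $V_i$, and a totally geodesic isometric immersion $\iota:N_0\times\dots\times N_k\to N$ such that $M=M_0\times\dots\times M_k$ and
\begin{equation}\label{eq:product}
f=\iota\circ(f_0\times f_1\times\dots\times f_k).
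\end{equation}
The map $f_0$ is an isometry, and $f_1,\dots,f_k$ are indecomposable.
\end{theorem}

We call $f_1,\dots,f_k$ the \emph{factors} of $f$. The spaces $M_i$ need not be irreducible: the Segre embedding $\CP^l\times\CP^m\to\CP^{lm+l+m}$ has a single factor. Splitting theorems were known for symmetric submanifolds (Naitoh, see \cite[Ch.~9]{BCO}) and for certain flat parallel submanifolds \cite{J4}. Thm.~\ref{th:splitting} is proved in Section~\ref{se:3}.

\subsection{Curvature invariance of the osculating space}
\begin{theorem}\label{th:osc}
If $f$ is indecomposable, then at least one of the following holds.
\begin{enumerate}
\item $V$ is curvature invariant.
\item $\dim M=1$.
\item $\dim W=\dim U=2$, and $h$ is complex bilinear with respect to suitable orthogonal complex structures on $W$ and $U$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{se:4}. It uses no classification.

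\subsection{The classification}
We do not distinguish immersions which differ by isometries of the domain and the target, or by a common constant rescaling of both metrics.

\begin{theorem}[Main Theorem]\label{th:main}
Every factor $f_i:M_i\to N_i$ $(i\geq1)$ in Eq.~\eqref{eq:product} is of exactly one of the following types.
\begin{itemize}
\item[\rm(E)] $N_i$ is Euclidean, and $f_i$ is 1-full and symmetric.
\item[\rm(S)] $N_i$ is irreducible and not flat, and $f_i$ is 1-full and symmetric.
\item[\rm(C)] $f_i$ is a circle and $\dim N_i\geq3$.
\item[\rm(G)] $f_i$ is the principal sphere in $\Gtwo/\SO(4)$.
\item[\rm(T)] $f_i$ is a Clifford plane of order at least two.
\end{itemize}
Conversely, every map of the form~\eqref{eq:product} with $\iota$ totally geodesic, $f_0$ an isometry and $f_1,\dots,f_k$ of these types is parallel.
\end{theorem}

Types (E) and (S) are listed in the work on symmetric submanifolds cited in the introduction. The theorem does not list the totally geodesic immersions $\iota$. These are themselves parallel, and their determination is a separate problem.

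\begin{corollary}\label{co:irreducible}
\begin{enumerate}
\item Suppose that $N$ is simply connected and irreducible, that $f$ is full and that $\dim M\geq2$. Then $f$ is symmetric or $f$ is the principal sphere.
\item Suppose that $M$ has no Euclidean de\,Rham factor, and that either $N$ has non-positive curvature or no de\,Rham factor of $M$ is a round 2-sphere. Then $f$ is a symmetric immersion followed by a totally geodesic one.
\end{enumerate}
\end{corollary}

Thm.~\ref{th:main} and Cor.~\ref{co:irreducible} are proved in Section~\ref{se:5}.

\subsection{Homogeneity of parallel submanifolds}
As in \cite{J2,J3}, we call $f(M)$ \emph{homogeneous} if it is an orbit of a connected Lie subgroup $G$ of the isometry group $\Iso(N)$. It has \emph{extrinsically homogeneous tangent holonomy bundle} if, in addition, $G$ can be chosen so that the parallel displacement in the orbit along each curve is induced by an element of $G$.

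Let $\fk\subset\so(\fp)$ be the isotropy Lie algebra of $\Iso(N)$. By Lemma~\ref{le:k},
\[
\fk=\so(\fe)\oplus R(\ext\fp)
\]
for a canonical subspace $\fe\subset\fp$. If $N$ is simply connected, then $\fe$ is the tangent space of its Euclidean de\,Rham factor. If $N$ is compact, or if its universal covering has no Euclidean factor, then $\fe=\{0\}$.

\begin{theorem}\label{th:homogeneous}
The following assertions are equivalent.
\begin{enumerate}
\item $f(M)$ is homogeneous.
\item $f(M)$ has extrinsically homogeneous tangent holonomy bundle.
\item For every $x\in W$ there is $A\in\fk$ with $A|V=\bh_x$.
\item For every factor of type {\rm(E)} we have $V_i\subset\fe$. For every factor of type {\rm(C)}, with initial values $x,\xi$ as in Example~\ref{ex:circle}, there is $A\in\fk$ with $Ax=\xi$ and $A\xi=-|\xi|^2x$.
\end{enumerate}
\end{theorem}

The equivalence of (b) and (c) is due to Jentsch \cite[Thm.~3.2]{J2}. Applying the theorem to a single circle, we see that the second condition in (d) says that this circle is homogeneous in $N$. So if $\fe=\{0\}$, homogeneity fails precisely when some factor lies in a flat or is a non-homogeneous circle.

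Let $\fh\subset\so(V)$ be the holonomy Lie algebra of the bundle $\osc f$ with the connection $\nabla^N$, introduced in \cite{J1}. The next corollary is the Main Theorem of \cite{J3}, with two-dimensional factors admitted and with a weaker hypothesis on $N$.

\begin{corollary}\label{co:J3}
Suppose that $\fe=\{0\}$ and that $M$ has no Euclidean factor. Let $M^1,\dots,M^r\subset M$ be the irreducible de\,Rham factors, regarded as slices through $p$, and put $D^j:=T_pM^j$. Then each $D^j$ is curvature invariant, and the following assertions are equivalent.
\begin{enumerate}
\item No $f(M^j)$ is contained in a flat of $N$.
\item $f(M)$ is homogeneous.
\item $f(M)$ has extrinsically homogeneous tangent holonomy bundle.
\item $\bh_x\in\fh$ for all $x\in W$.
\item Each totally geodesic submanifold $\exp^N(D^j)$ is locally irreducible.
\end{enumerate}
\end{corollary}

The proofs of Thm.~\ref{th:homogeneous} and Cor.~\ref{co:J3} are in Section~\ref{se:6}.

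\section{Proof of Theorem~\ref{th:splitting}}\label{se:3}
For a Euclidean space $F$ we identify $\ext F$ with $\so(F)$ by means of $\g{B}{v\wedge w}=\g{Bv}{w}$. Then $R$ is a symmetric endomorphism of $\ext\fp$. The Lie algebra of $\Iso(N)$ is $\fk\oplus\fp$, with $[A,v]=Av$ and $[v,w]=-R(v,w)$ for $A\in\fk$ and $v,w\in\fp$. In particular,
\begin{equation}\label{eq:derivation}
[A,R(v,w)]=R(Av,w)+R(v,Aw).
\end{equation}

We recall some standard facts about parallel immersions; see \cite{J1} and \cite[Sec.~2]{J2}. The bundle $\osc f$ is parallel with respect to both $\nabla^N$ and the \emph{split connection} $\nabla^\spl:=\nabla^M\oplus\nabla^\bot$. On $\osc f$ we have $\nabla^N=\nabla^\spl+\bh$, and $\bh$ is $\nabla^\spl$-parallel. Hence $R(x,y)V\subset V$ and
\begin{equation}\label{eq:Gauss}
R(x,y)|V=R^\spl(x,y)+[\bh_x,\bh_y]\qquad(x,y\in W),
\end{equation}
where $R^\spl=R^M\oplus R^\bot$ is the curvature of $\nabla^\spl$ on $\osc f$.

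An even element $\delta\in\so(V)$ is a \emph{derivation of $h$} if $\delta h(x,y)=h(\delta x,y)+h(x,\delta y)$ for all $x,y\in W$. Equivalently, $[\delta,\bh_x]=\bh_{\delta x}$ for all $x\in W$. A derivation is determined by its restriction to $W$. Since $h$ is parallel, each $R^\spl(x,y)$ is a derivation. Since $R^M$ is parallel too, the right hand side of Eq.~\eqref{eq:Gauss} defines a $\nabla^\spl$-parallel tensor.

We will also use the following two results.

\medskip\noindent
\emph{Rigidity} \cite{St}. Let $\gamma$ be the geodesic of $M$ with $\dot\gamma(0)=x\in W$, and let $\Phi_t:V\to T_{f(\gamma(t))}N$ be the $\nabla^\spl$-parallel displacement along $\gamma$. Then $c:=f\circ\gamma$ and $\Phi$ solve the system of ordinary differential equations
\begin{equation}\label{eq:ODE}
\dot c(t)=\Phi_tx,\qquad\nabla^N_t(\Phi_tv)=\Phi_t\bh_xv\quad(v\in V).
\end{equation}
So $f$ is determined by its \emph{2-jet} at $p$, that is, by its value, its differential and its second fundamental form at $p$.

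\medskip\noindent
\emph{Reduction of the codimension} (\cite{D}, in the form stated in \cite[Sec.~2.1]{J2}). If $V$ lies in a curvature invariant subspace $F$, then $f(M)$ lies in the totally geodesic submanifold $\exp^N(F)$. In particular, $f$ is full if and only if $V$ lies in no proper curvature invariant subspace.

\medskip
Now we introduce two subspaces of $\ext V=\so(V)$:
\begin{align*}
\Lambda&:=\mathrm{span}\{\,gx\wedge gy\mid g\in L,\ x,y\in W\,\},\\
\fc&:=\{\,B\in\so(V)\mid B\text{ is odd and commutes with }L\,\}.
\end{align*}
The following lemma is essentially contained in \cite{J1} and \cite[Sec.~2.1]{J4}.

\begin{lemma}\label{le:equivariance}
For $\omega\in\Lambda$ and $g\in L\cup\{\sigma\}$ we have $R(\omega)V\subset V$ and
\begin{equation}\label{eq:equivariance}
R(g\omega)|V=g\circ R(\omega)\circ g^{-1}.
\end{equation}
Moreover, $\fh=\{\,R(\omega)|V\mid\omega\in\Lambda\,\}$.
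\end{lemma}
\begin{proof}
Let $c$ be a piecewise smooth curve in $M$ starting at $p$. Let $P^N_t$ and $P^\spl_t$ be the two parallel displacements along $c$, and put $g(t):=(P^N_t)^{-1}\circ P^\spl_t\in\SO(V)$. Then $\dot g=g\circ\bh_{x(t)}$ with $x(t):=(P_t^\spl)^{-1}\dot c(t)$. Thus $g(t)\in L$, and every element of $L$ is obtained from a broken geodesic.

The curvature tensor of $N$ is $\nabla^N$-parallel. By Eq.~\eqref{eq:Gauss}, its restriction to $TM\times TM\times\osc f$ is also $\nabla^\spl$-parallel. Therefore
\[
R(gx,gy)\,gv=g\,R(x,y)v\qquad(g\in L,\ x,y\in W,\ v\in V).
\]
This also holds for $g\in L\sigma$, because $R(x,y)|V$ is even. Since $\sigma L\sigma=L$, the set $L\cup L\sigma$ is a group, and Eq.~\eqref{eq:equivariance} follows. By the theorem of Ambrose and Singer, $\fh$ is spanned by the endomorphisms $(P^N_t)^{-1}R^N(P_t^\spl x,P_t^\spl y)P^N_t|V=R(g(t)x,g(t)y)|V$.
\end{proof}

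The next lemma is the key step: it shows that $\Lambda$ is almost all of $\ext V$. Its proof extends the argument by which the curvature invariance of $U$ is obtained in \cite{J1}. An odd centralizer, that of $\fh$, is also the main tool of \cite{J2,J3}.

\begin{lemma}\label{le:key}
The orthogonal complement of $\Lambda$ in $\ext V$ is $\fc$.
\end{lemma}
\begin{proof}
The elements of $\fc$ are fixed by $L$ and orthogonal to $\ext W$. Hence $\fc\subset\Lambda^\bot$.

For the converse, we regard the elements of $\Lambda^\bot$ as 2-forms on $V$. All of them vanish on $W\times W$. Let $\beta\in\Lambda^\bot$ and $x,y,z,w\in W$. Since $\Lambda^\bot$ is $\fl$-invariant, it contains
\[
\beta_z:=\beta(\bh_z\,\cdot\,,\,\cdot\,)+\beta(\,\cdot\,,\bh_z\,\cdot\,).
\]
The equation $\beta_z(x,y)=0$ reads $\beta(h(z,x),y)=\beta(h(z,y),x)$. So $\beta(h(z,x),y)$ is symmetric in $x,y,z$. We apply this conclusion to $\beta_w$ in place of $\beta$. Because $\bh_wh(z,x)\in W$, we find that
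\[
\beta_w(h(z,x),y)=\beta(h(z,x),h(w,y))
\]
is symmetric in $x,y,z$. It is also symmetric in $w,y$, hence in all four arguments. But it changes sign when $(z,x)$ and $(w,y)$ are interchanged. So it is zero, and $\beta$ vanishes on $U\times U$.

Thus every $B\in\Lambda^\bot$ is odd. The element $[\bh_z,B]$ is then even and belongs to $\Lambda^\bot$. Therefore it vanishes, and $B\in\fc$.
\end{proof}

\begin{lemma}\label{le:module}
\begin{enumerate}
\item Every $L$-invariant subspace of $V$ is $\sigma$-invariant.
\item Let $V=V_0\oplus\dots\oplus V_k$ be a decomposition as in Thm.~\ref{th:splitting}, and put $W_i:=V_i\cap W$ and $U_i:=V_i\cap U$. Then $V_0=W_0$, and $U_i$ is spanned by $h(W_i,W_i)$. For $x\in W_i$ and $j\neq i$ we have $\bh_x|V_j=0$. The decomposition is unique up to order.
\item Every derivation of $h$ preserves each $V_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a): The orthogonal projection onto an invariant subspace is symmetric and commutes with all $\bh_x$. Its odd part $C$ has the same two properties. For $x,y,z\in W$ we get
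\[
\g{Ch(x,y)}{z}=\g{\bh_xCy}{z}=-\g{Cy}{h(x,z)}=-\g{Ch(x,z)}{y}.
\]
This expression is symmetric in $x,y$ and skew in $y,z$, so it vanishes. Hence $C|U=0$. As $C$ is odd and symmetric, $C=0$.

For (b): By (a), $V_i=W_i\oplus U_i$. For $i\neq j$ we have $h(W_i,W_j)\subset V_i\cap V_j=\{0\}$. Since the values of $h$ span $U$, it follows that $h(W_i,W_i)$ spans $U_i$. In particular $U_0=\{0\}$. For $x\in W_i$, the odd skew endomorphism $\bh_x|V_j$ vanishes on $W_j$ and is therefore zero. Consequently
\begin{equation}\label{eq:L}
L=L_1\times\dots\times L_k\quad\text{with}\quad L_i\subset\SO(V_i).
\end{equation}
So the modules $V_1,\dots,V_k$ are pairwise inequivalent, which gives the uniqueness.

For (c): If $\delta$ is a derivation, then $\exp(t\delta)$ normalizes $L$. It therefore permutes the $V_i$, and by continuity it preserves each of them.
\end{proof}

\paragraph{Proof of Thm.~\ref{th:splitting}}
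\begin{proof}
The first assertion is part of Lemma~\ref{le:module}~(b). By part (c) of that lemma, the $W_i$ are invariant under all $R^M(x,y)$, hence under the holonomy group of $M$. The de\,Rham theorem gives $M=M_0\times\dots\times M_k$, where $M_i$ has tangent space $W_i$.

Let $x\in W_i$ and $y\in W_j$ with $i\neq j$. Then $R^M(x,y)=0$, so the derivation $R^\spl(x,y)$ vanishes. Also $[\bh_x,\bh_y]=0$. Thus $R(x,y)V=\{0\}$ by Eq.~\eqref{eq:Gauss}. By Eq.~\eqref{eq:L}, the $L$-orbit of $W_i\wedge W_j$ spans $V_i\wedge V_j$. So Lemma~\ref{le:equivariance} yields $R(V_i,V_j)V=\{0\}$, and Lemma~\ref{le:vanishing} improves this to $R(V_i,V_j)=\{0\}$.

Hence the subalgebras $\fg_i\subset\fk\oplus\fp$ generated by the $V_i$ commute with each other. The space $\fp_i:=\fg_i\cap\fp$ is the smallest curvature invariant subspace containing $V_i$. We have
\begin{equation}\label{eq:pi}
\fp_i=V_i+R(\ext\fp_i)\fp_i,\qquad R(\fp_i,\fp_j)=\{0\},\qquad R(\ext\fp_i)\fp_j=\{0\}\qquad(i\neq j).
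\end{equation}
Curvature endomorphisms are skew, so $R(\ext\fp_i)\fp_i$ is orthogonal to $\fp_j$. As the $V_i$ are pairwise orthogonal, so are the $\fp_i$. Moreover, $\fp_0=W_0$ by Eq.~\eqref{eq:Gauss}.

Let $N_i$ be the simply connected symmetric space determined by $\fp_i$. Then $\bar N:=N_0\times\dots\times N_k$ is the universal covering of $\exp^N(\fp_0\oplus\dots\oplus\fp_k)$. Let $\iota:\bar N\to N$ be the resulting immersion. By the reduction of the codimension, $f=\iota\circ\bar f$ with $\bar f:M\to\bar N$. In the notation of the proof of Lemma~\ref{le:equivariance}, along any curve from $p$ we have
\[
P^\spl_tW_i=P^N_t\,g(t)W_i\subset P^N_tV_i\subset P^N_t\fp_i.
\]
So the differential of $\bar f$ maps $TM_i$ into $TN_i$ at every point. This means that $\bar f=f_0\times\dots\times f_k$. Each $f_i$ is parallel with osculating space $V_i$, and it is full by the choice of $\fp_i$. For $i\geq1$ its group is $L_i$, so $f_i$ is indecomposable. Finally, $f_0$ is a local isometry between complete, simply connected spaces, hence an isometry.
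\end{proof}

\section{Proof of Theorem~\ref{th:osc}}\label{se:4}
\begin{proof}
By Schur's Lemma, the algebra $\mathcal C$ of endomorphisms of $V$ which commute with $L$ is isomorphic to $\R$, $\C$ or $\mathbb H$. Its symmetric elements are the real scalars, and its skew elements are the imaginary ones. Conjugation by $\sigma$ is an involutive automorphism of $\mathcal C$ whose $(-1)$-eigenspace is $\fc$. Hence $d:=\dim\fc$ is at most $2$, and $\fc$ has a basis $J_1,\dots,J_d$ of anticommuting orthogonal complex structures. If $d=2$, then $\dim V$ is divisible by $4$.

Let $\nu\in\fp$ be orthogonal to $V$. For fixed $v_3\in V$, the 2-form $\g{R(\,\cdot\,,\,\cdot\,)v_3}{\nu}$ on $V$ annihilates $\Lambda$, by Lemma~\ref{le:equivariance}. According to Lemma~\ref{le:key}, there are linear forms $\varphi_1,\dots,\varphi_d$ on $V$ with
\begin{equation}\label{eq:phi}
\g{R(v_1,v_2)v_3}{\nu}=\sum_{b=1}^d\g{J_bv_1}{v_2}\,\varphi_b(v_3)\qquad(v_1,v_2,v_3\in V).
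\end{equation}
Suppose that $\dim V>d(d+1)$. Then there is a unit vector $v\in V$ with $\varphi_b(v)=\varphi_b(J_av)=0$ for all $a,b$. For any $w\in V$, the Bianchi identity for the triple $(v,J_av,w)$ and Eq.~\eqref{eq:phi} give $\varphi_a(w)=0$. Since $\nu$ was arbitrary, (a) holds.

Two cases remain. If $d=1$ and $\dim V=2$, then (b) holds. If $d=2$ and $\dim V=4$, then $\dim W=\dim U=2$, because $J_1$ interchanges $W$ and $U$. The complex structure $I:=J_1J_2$ is even and commutes with every $\bh_x$. So $h(x,Iy)=Ih(x,y)$, and (c) holds.
\end{proof}

\section{Proof of Theorem~\ref{th:main} and Corollary~\ref{co:irreducible}}\label{se:5}
We first treat case (a) of Thm.~\ref{th:osc}. That 1-full parallel immersions are symmetric is known \cite[Thm.~1]{J1}.

\begin{lemma}\label{le:1full}
Suppose that $N$ is simply connected, $f$ is indecomposable and $V=\fp$. Then $R$ is $L$-invariant, and $f$ is of type {\rm(E)} or {\rm(S)}. For type {\rm(S)} we have $\bh_x\in R(\ext V)$ for all $x\in W$.
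\end{lemma}
\begin{proof}
For $g\in L\cup\{\sigma\}$, consider the symmetric bilinear form $\g{R(g\omega)}{g\omega'}-\g{R(\omega)}{\omega'}$ on $\ext V=\Lambda\oplus\fc$. It vanishes for $\omega\in\Lambda$, by Lemma~\ref{le:equivariance}. It vanishes for $\omega,\omega'\in\fc$, because $g$ acts on $\fc$ as $\pm\Id$. So $g$ preserves $R$.

In particular, $\sigma$ is the differential of an isometry $t_p$ of $N$. The immersions $t_p\circ f$ and $f\circ s_p$ have the same 2-jet, so they are equal. As $p$ was arbitrary, $f$ is symmetric.

The connected group $L$ preserves $R$, hence each summand of the de\,Rham decomposition of $\fp$. Since $L$ is irreducible, $N$ is Euclidean or irreducible. In the non-flat case, every skew derivation of $R$ lies in $R(\ext V)$.
\end{proof}

The following proposition settles case (c) of Thm.~\ref{th:osc}.

\begin{proposition}\label{p:surfaces}
\begin{enumerate}
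\item The principal sphere and the Clifford planes are full and parallel, and they satisfy condition {\rm(c)} of Thm.~\ref{th:osc}.
\item Suppose that $N$ is simply connected, and that $f$ is full and satisfies condition {\rm(c)} of Thm.~\ref{th:osc}. Then $\bh_x\in\fh$ for all $x\in W$. If $V\neq\fp$, then $f$ is of type {\rm(G)} or {\rm(T)}.
\end{enumerate}
\end{proposition}

It is proved in Sections~\ref{se:5.1}--\ref{se:5.3}.

\paragraph{Proof of Thm.~\ref{th:main} and Cor.~\ref{co:irreducible}}
\begin{proof}
Each factor $f_i$ is full and indecomposable, with a simply connected target. If $V_i$ is curvature invariant, then $V_i=\fp_i$ and Lemma~\ref{le:1full} applies. Otherwise, by Thm.~\ref{th:osc} and Prop.~\ref{p:surfaces}~(b), $f_i$ is of type (C), (G) or (T). The five types clearly exclude each other. The converse follows from Prop.~\ref{p:surfaces}~(a), since direct products and totally geodesic immersions preserve parallelity.

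In Cor.~\ref{co:irreducible}~(a), $\iota$ is an isometry and the product~\eqref{eq:product} has only one non-trivial term, which cannot be of type (C) or (T). In part (b), the hypotheses exclude the types (C), (G) and (T), and a product of symmetric immersions is symmetric.
\end{proof}

\subsection{Proof of Proposition~\ref{p:surfaces}~(a)}\label{se:5.1}
For $x\in\fp$ and $A\in\fk$, the differentials $\psi_t:=T_o\exp(t(x+A))$ satisfy
\begin{equation}\label{eq:psi}
\nabla^N_t(\psi_tv)=\psi_tAv\qquad(v\in\fp).
\end{equation}

\begin{lemma}\label{le:orbit}
Let $W$ be the tangent space at $o$ of the orbit of a connected Lie subgroup of $\Iso(N)$ with Lie algebra $\fs$, and let $U\subset\fp$ be a subspace orthogonal to $W$. Suppose that for each $x\in W$ there is $A_x\in\fk$ with $x+A_x\in\fs$, $A_xW\subset U$ and $A_xU\subset W$. Then the orbit is parallel and $h(x,y)=A_xy$.
\end{lemma}
\begin{proof}
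We apply Eq.~\eqref{eq:psi} to $x+A_x$. For $y\in W$ it shows that $\psi_ty$ is $\nabla^M$-parallel and that $h(x,y)=A_xy\in U$. For $\xi\in U$ it shows that $\psi_t\xi$ is $\nabla^\bot$-parallel. Since $h(\psi_ty,\psi_tz)=\psi_th(y,z)$, the covariant derivative of $h$ vanishes at $o$. By homogeneity it vanishes everywhere.
\end{proof}

We extend all tensors, including the scalar product, complex multilinearly.

\paragraph{The principal sphere.}
Here $W^\C$ is spanned by $E_1$ and $F_1$. We take $A_{E_1}:=\sqrt{5/3}\,\ad E_2$ and $A_{F_1}:=\sqrt{5/3}\,\ad F_2$, and we let $U^\C$ be spanned by the root vectors $[E_2,E_1]$ and $[F_2,F_1]$. We have
\[
[F_2,E_1]=0,\qquad[E_2,[E_2,E_1]]=0,\qquad[F_2,[E_2,E_1]]=E_1,
\]
together with the conjugate relations. So Lemma~\ref{le:orbit} applies, with $h(E_1,F_1)=0$ and $h(E_1,E_1)=\sqrt{5/3}\,[E_2,E_1]$. Thus $h$ is complex bilinear. Since $[[E_2,E_1],F_1]=3E_2$, the space $V$ generates the whole Lie algebra. Hence the immersion is full.

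\paragraph{The Clifford planes.}
We use the unitary basis $(1,\varepsilon^j,\varepsilon^{2j})/\sqrt3$ $(j=0,1,2)$ of $\C^3$ and the corresponding matrix units $e_{jk}$. Then $\phi(z)=\exp\big(\frac\ii2(zP+\bar zP^{-1})\big)\phi(0)$ with $P=e_{10}+e_{21}+e_{02}$. The $\fp^\C$-component of $P$ is $a:=e_{10}+e_{02}$, and its $\fk^\C$-component is $e_{21}$. Put $b:=e_{20}-e_{01}$. The conjugation is $\bar X=-X^*$, and $a,b,\bar a,\bar b$ is a Hermitian orthogonal basis of $T_o\CP^2\otimes\C$ whose members have equal length. One computes
\[
[e_{21},a]=b,\quad[e_{21},b]=0,\quad[e_{12},a]=0,\quad[e_{12},b]=a,\quad[a,b]=2e_{00}-e_{11}-e_{22}.
\]
A Clifford plane is an orbit map for the Lie algebra whose complexification is spanned by $e+A$ and $\bar e+\bar A$, where
\[
e:=(\theta_\alpha a)_{\alpha=1,\dots,n},\qquad A:=(\theta_\alpha e_{21})_{\alpha=1,\dots,n}.
\]
With $u:=(\theta_\alpha^2b)_{\alpha=1,\dots,n}$ we get $Ae=u$, $Au=0$, $\bar Ae=0$ and $\bar Au=-e$. So Lemma~\ref{le:orbit} applies, with $h(e,e)=u$ and $h(e,\bar e)=0$. Again $h$ is complex bilinear. Furthermore,
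\begin{equation}\label{eq:Tmodel}
\big(-\tfrac13R(e,u)\big)^2=\theta_\alpha^6\,\Id\quad\text{on the $\alpha$-th copy of $T_o\CP^2\otimes\C$.}
\end{equation}
These eigenvalues are distinct, and $V$ projects onto each copy of $T_o\CP^2$. Hence $\fp$ is the only curvature invariant subspace containing $V$, and the immersion is full. \qed

\subsection{Proof of Proposition~\ref{p:surfaces}~(b)}\label{se:5.2}
\textbf{\boldmath In Sections~\ref{se:5.2} and~\ref{se:5.3}, we assume that $N$ is simply connected, and that $f$ is full and satisfies condition (c) of Thm.~\ref{th:osc}.}

Write $V^\C=V^{1,0}\oplus V^{0,1}$. Choose $e\in W^\C\cap V^{1,0}$ with $\g{e}{\bar e}=1$, and put $u:=h(e,e)$. After rescaling the metrics we may assume that $\g{u}{\bar u}=1$. Then $e,u$ is a unitary basis of $V^{1,0}$, and $h(e,\bar e)=0$. It follows that
\begin{equation}\label{eq:he}
\bh_e:\ e\mapsto u,\quad u\mapsto0,\quad\bar u\mapsto-\bar e,\quad\bar e\mapsto0,
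\end{equation}
and $\bh_{\bar e}$ is the conjugate map. Hence $L=\mathrm{SU}(V^{1,0})$.

Let $K$ be the Gaussian curvature of $M$. The derivation $R^\spl(e,\bar e)$ multiplies $e$ by $K$, and therefore $u$ by $2K$. The commutator $[\bh_e,\bh_{\bar e}]$ multiplies $e$ by $1$ and $u$ by $-1$. By Eq.~\eqref{eq:Gauss}, $R(e,\bar e)$ multiplies $e$ and $u$ by
\[
\lambda:=K+1\quad\text{and}\quad\mu:=2K-1,
\]
respectively. As $L$ is transitive on the unit sphere of $V^{1,0}$, Lemma~\ref{le:equivariance} and polarization give
\begin{equation}\label{eq:R11}
R(v,\bar w)z=(\lambda-\mu)\g{z}{\bar w}\,v+\mu\g{v}{\bar w}\,z\qquad(v,w,z\in V^{1,0}).
\end{equation}
The endomorphism $R(v,\bar w)$ also preserves $V^{0,1}$, and its action there is determined by skew-symmetry.

Put $\fg:=R(\ext\fp)\oplus\fp$. Since $f$ is full, this Lie algebra is generated by $V$.

\medskip\noindent
\textbf{Step 1: $\lambda\neq0$ and $\lambda\neq\mu$.}
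If $\lambda=0$, then $R(e,\bar e)$ annihilates $W$, so it vanishes by Lemma~\ref{le:vanishing}. This contradicts $\mu=-3$. Hence we can define
\[
E_1:=e,\qquad F_1:=-\tfrac2\lambda\,\bar e,\qquad H_1:=[E_1,F_1]=\tfrac2\lambda R(e,\bar e).
\]
This is an $\fsl_2$-triple in $\fg^\C$. If $\lambda=\mu$, then $R(e,\bar u)$ annihilates $V$, so it vanishes by Lemma~\ref{le:vanishing}. Then $[E_1,\bar u]=0$ and $[H_1,\bar u]=-2\bar u$. This is impossible in a finite dimensional $\fsl_2$-module.

\medskip\noindent
\textbf{Step 2: Chevalley generators.}
Put
\[
E_2:=\frac{R(u,\bar e)}{\lambda-\mu},\qquad F_2:=\frac{R(e,\bar u)}{\lambda-\mu},\qquad H_2:=[E_2,F_2],\qquad m:=\frac{2(\lambda-\mu)}{\lambda}.
\]
By Eq.~\eqref{eq:he} and~\eqref{eq:R11}, we have $E_2|V^\C=\bh_e$ and $F_2|V^\C=-\bh_{\bar e}$. The bivector $u\wedge\bar e=\bh_e\cdot(e\wedge\bar e)$ lies in $\Lambda^\C$. So $\bh_x\in\fh$ for all $x\in W$, which is the first assertion of Prop.~\ref{p:surfaces}~(b).

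The element $H_2$ multiplies $e,u,\bar e,\bar u$ by $-1,1,1,-1$, respectively. Using Eq.~\eqref{eq:derivation}, we obtain $[H_1,H_2]=0$, $[E_1,F_2]=[E_2,F_1]=0$ and
\[
[H_i,E_j]=a_{ij}E_j,\quad[H_i,F_j]=-a_{ij}F_j\quad\text{with}\quad(a_{ij})=\begin{pmatrix}2&-m\\-1&2\end{pmatrix}.
\]
Since $u=[E_2,E_1]$, the elements $E_i,F_i$ generate $\fg^\C$. For the first $\fsl_2$-triple, $E_2$ is a lowest weight vector of weight $-m\neq0$. So $m$ is a positive integer. Solving for $K$ gives
\[
K=\frac{4-m}{m+2}.
\]
The Serre relations $(\ad E_i)^{1-a_{ij}}E_j=(\ad F_i)^{1-a_{ij}}F_j=0$ $(i\neq j)$ also follow from the representation theory of $\fsl_2$.

\medskip\noindent
\textbf{Step 3: The case $m\neq4$.}
Here the weights $\alpha_1,\alpha_2$ of $E_1,E_2$ with respect to $H_1,H_2$ are linearly independent. The finite set of weights of $\fg^\C$ is invariant under the reflections $s_i(\alpha):=\alpha-\alpha(H_i)\alpha_i$. So $s_1s_2$ has finite order. Its trace is $m-2$, and therefore $m\leq3$.

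By Serre's theorem \cite[\S18]{Hu}, $\fg^\C$ is the simple Lie algebra of type $\mathrm A_2$, $\mathrm B_2$ or $\Gtwo$ for $m=1,2,3$, respectively. The space $\fp^\C$ is the sum of the root spaces of those roots in which $\alpha_1$ has an odd coefficient. For $m=1,2$ there are four such roots, so $V=\fp$.

For $m=3$ we have $K=1/5$ and $\lambda=6/5$. The generators then determine all the data:
\begin{itemize}
\item the real form, by $\bar E_1=-\frac\lambda2F_1$ and $\bar E_2=-F_2$;
\item the decomposition $\fg=R(\ext\fp)\oplus\fp$;
\item the invariant scalar product on the irreducible module $\fp$, by $\g{e}{\bar e}=1$;
\item the 2-jet of $f$, by $e=E_1$ and $u=[E_2,E_1]$.
\end{itemize}
A simply connected symmetric space is determined by its metric and curvature tensor at one point. So, by rigidity, there is at most one immersion with $m=3$. The principal sphere satisfies our assumptions by Section~\ref{se:5.1}, and it has $K>0$ and $V\neq\fp$. Hence it is this immersion.

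It remains to treat $m=4$.

\subsection{The flat case}\label{se:5.3}
For $m=4$ we have $K=0$, $\lambda=1$ and $\mu=-1$. We show that $f$ is a Clifford plane. Its order is then at least two if $V\neq\fp$.

By Eq.~\eqref{eq:R11}, $R(e,\bar e)+R(u,\bar u)$ annihilates $V$, so it vanishes by Lemma~\ref{le:vanishing}. Consequently $H_2=R(u,\bar u)=-R(e,\bar e)$. Put $T:=-\frac13R(e,u)$. The Bianchi identity $R(e,u)\bar w=R(e,\bar w)u-R(u,\bar w)e$ and Eq.~\eqref{eq:R11} give
\begin{equation}\label{eq:T}
T\bar e=u,\qquad T\bar u=-e,\qquad\bar Te=\bar u,\qquad\bar Tu=-\bar e.
\end{equation}
The complexification of $R(\ext V)$ is spanned by $E_2,F_2,H_2,T,\bar T$. By Eq.~\eqref{eq:derivation}, $T$ and $\bar T$ commute with $E_2$ and $F_2$, and
\[
[\bar T,T]=\tfrac13\big(R(u,\bar u)+R(e,\bar e)\big)=0.
\]
So $T$ commutes with all of $R(\ext V)$.

The Hermitian adjoint of $T$ on $\fp^\C$ is $-\bar T$. Hence $T$ is a normal operator, and $T^*T=\Id$ on $V^\C$ by Eq.~\eqref{eq:T}. Thus $V^\C$ lies in the sum of the eigenspaces $P_\zeta$ of $T$ with $|\zeta|=1$. On $P_\zeta$ we have $\bar T=-\bar\zeta\,\Id$, which implies $\overline{P_\zeta}=P_{-\zeta}$. Let $v_\zeta$ denote the $P_\zeta$-component of a vector $v$. Then
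\begin{equation}\label{eq:components}
\begin{gathered}
(\bar e)_\zeta=\zeta^{-1}u_\zeta,\qquad(\bar u)_\zeta=-\zeta^{-1}e_\zeta,\\
E_2e_\zeta=u_\zeta,\qquad F_2u_\zeta=e_\zeta,\qquad E_2u_\zeta=F_2e_\zeta=0.
\end{gathered}
\end{equation}

\emph{We claim that $R(v_\zeta,w_\eta)=0$ for all $v,w\in V^\C$ whenever $\zeta+\eta\neq0$.}
To see this, note that $\ad T$ acts on $R(P_\zeta,P_\eta)$ as multiplication by $\zeta+\eta$, and that it annihilates both
\[
R(e,u)=\sum_{\zeta,\eta}R(e_\zeta,u_\eta)\quad\text{and}\quad R(e,\bar e)=\sum_{\zeta,\eta}\eta^{-1}R(e_\zeta,u_\eta).
\]
An unordered pair of points on the unit circle is determined by its sum, provided that this sum is not zero. Hence $R(e_\zeta,u_\zeta)=0$, and for $\eta\neq\pm\zeta$,
\[
R(e_\zeta,u_\eta)+R(e_\eta,u_\zeta)=0,\qquad\eta^{-1}R(e_\zeta,u_\eta)+\zeta^{-1}R(e_\eta,u_\zeta)=0.
\]
So $R(e_\zeta,u_\eta)=0$ whenever $\zeta+\eta\neq0$. Taking commutators with $E_2$ and $F_2$ gives $R(u_\zeta,u_\eta)=R(e_\zeta,e_\eta)=0$. The claim now follows from Eq.~\eqref{eq:components}.

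Let $\pm\zeta_1,\dots,\pm\zeta_n$ be the distinct eigenvalues which occur in $V^\C$. Let $\pi_\alpha$ be the orthogonal projection onto $P_{\zeta_\alpha}\oplus P_{-\zeta_\alpha}$. It is a real operator which commutes with $R(\ext V)$. Put $Q_\alpha:=\pi_\alpha V$.

The group $L$ is irreducible on $V$ and is generated by the action of $E_2$ and $F_2$. So, by Schur's Lemma, $\pi_\alpha:V\to Q_\alpha$ is a homothety. We denote its factor by $\rho_\alpha>0$; then $\sum\rho_\alpha^2=1$. By Eq.~\eqref{eq:components}, $Q_\alpha^\C$ is spanned by $e_{\pm\zeta_\alpha}$ and $u_{\pm\zeta_\alpha}$. Therefore $Q_\alpha$ is invariant under $R(\ext V)$.

For $\alpha\neq\beta$ the claim gives $R(Q_\alpha,Q_\beta)=\{0\}$. The Bianchi identity then gives $R(Q_\beta,Q_\beta)Q_\alpha=\{0\}$. Thus
\begin{equation}\label{eq:Qalpha}
R(\pi_\alpha v,\pi_\alpha w)\,\pi_\alpha z=R(v,w)\,\pi_\alpha z\in Q_\alpha\qquad(v,w,z\in V).
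\end{equation}
Hence $Q_1\oplus\dots\oplus Q_n$ is curvature invariant. It contains $V$, so it equals $\fp$.

Consider the basis of $\fp^\C$ formed by the vectors $\pi_\alpha e,\pi_\alpha u,\pi_\alpha\bar e,\pi_\alpha\bar u$. In this basis, the scalar product depends only on the numbers $\rho_\alpha$. The actions of $E_2,F_2,H_2$ are given by Eq.~\eqref{eq:he}. The actions of $T$ and $\bar T$ are given by Eq.~\eqref{eq:T} together with $T^2=\zeta_\alpha^2\,\Id$ and $\bar T=-T^{-1}$ on $Q_\alpha^\C$. So, by Eq.~\eqref{eq:Qalpha}, the tensor $R$ depends only on the numbers $\zeta_\alpha^2$. The 2-jet of $f$ is given by $e=\sum\pi_\alpha e$ and $u=\sum\pi_\alpha u$. By rigidity, the numbers $\rho_\alpha$ and $\zeta_\alpha^2$ therefore determine $N$ and $f$.

Finally, choose $\theta_\alpha$ with $\theta_\alpha^6=\zeta_\alpha^2$. Scale the metrics of the $n$ copies of $\CP^2$ so that the vector $a$ from Section~\ref{se:5.1} has Hermitian length $\rho_\alpha$ in the $\alpha$-th copy. The resulting Clifford plane is flat and satisfies our assumptions. By Eq.~\eqref{eq:Tmodel}, it has the same numbers $\rho_\alpha$ and $\zeta_\alpha^2$ as $f$. So it coincides with $f$. This completes the proof of Prop.~\ref{p:surfaces}. \qed

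\section{Proof of Theorem~\ref{th:homogeneous} and Corollary~\ref{co:J3}}\label{se:6}
We keep the notation $W_i,U_i,V_i,\fp_i$ of Section~\ref{se:3}.

\begin{lemma}\label{le:inner}
Let $f_i$ be a factor of type {\rm(S)}, {\rm(G)} or {\rm(T)}, and let $x,y\in W_i$. Then $\bh_y=R(\omega)|V$ for some $\omega\in\ext V_i$, and $[\bh_x,\bh_y]\in\fh$.
\end{lemma}
\begin{proof}
By Eq.~\eqref{eq:pi} and Lemma~\ref{le:module}, both $R(\ext V_i)$ and $\bh_y$ annihilate $V_j$ for $j\neq i$. For the types (G) and (T), both assertions therefore follow from Prop.~\ref{p:surfaces}~(b) and Lemma~\ref{le:equivariance}.

For type (S), Lemma~\ref{le:1full} provides $\omega$. It also shows that $R|V_i$ is $L$-invariant, whence $[\bh_x,\bh_y]=R(\bh_x\cdot\omega)|V$. Since $\bh_x$ annihilates $\fc$ and acts skew-symmetrically on $\ext V$, the bivector $\bh_x\cdot\omega$ is orthogonal to $\fc$. So it lies in $\Lambda$ by Lemma~\ref{le:key}, and Lemma~\ref{le:equivariance} gives the result.
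\end{proof}

\paragraph{Proof of Thm.~\ref{th:homogeneous}}
\begin{proof}
The implication (b)$\Rightarrow$(a) is trivial.

For (a)$\Rightarrow$(d): Let $f(M)=G\,o$. An orbit is an initial submanifold, so $f:M\to G\,o$ is a smooth surjective immersion. It is therefore a local isometry.

Let $x\in W_i$. There is $A\in\fk$ such that $x+A$ lies in the Lie algebra of $G$. The maps $\psi_t$ from Eq.~\eqref{eq:psi} preserve the tangent spaces and the second fundamental form of the orbit. The same is true of the $\nabla^\spl$-parallel displacement $P^\spl_t$ along the curve $\exp(t(x+A))\,o$. Differentiating $(P^\spl_t)^{-1}\circ\psi_t|V$ at $t=0$, we see that $AV\subset V$ and that
\[
\delta:=A|V-\bh_x
\]
is a derivation of $h$. By Lemma~\ref{le:module}, $\delta$ and $A$ preserve $V_i$.

Suppose that $f_i$ is of type (C). Then $W_i$ and $U_i$ are lines, so $\delta|V_i=0$. Thus $A|V_i=\bh_x|V_i$, as required.

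Suppose that $f_i$ is of type (E). Then $R(V_i,V_i)=\{0\}$ by Lemma~\ref{le:vanishing}, so $AV_i\subset\fe$ by Lemma~\ref{le:flat}. By the theorem of Ferus \cite{F1,F2}, a complete parallel submanifold of a Euclidean space whose second fundamental form has trivial kernel lies in a round sphere. Hence there is $\eta\in U_i$ with $S_\eta=\Id$ on $W_i$. Then $S_{\delta\eta}=[\delta,S_\eta]=0$ on $W_i$, so $\delta\eta=0$ and $A\eta=-x$. Since $x\in W_i$ was arbitrary, $W_i\subset\fe$. For $y\in W_i$ we also get $h(x,y)=Ay-\delta y\in\fe$. Thus $V_i\subset\fe$.

For (d)$\Rightarrow$(c): By linearity we may assume that $x\in W_i$ with $i\geq1$. For the types (S), (G) and (T) we use Lemma~\ref{le:inner}. For type (E) we have $\bh_x\in\so(V_i)\subset\so(\fe)\subset\fk$.

For type (C), the hypothesis gives $A\in\fk$ with $A|V_i=\bh_x|V_i$, where we may assume $x\neq0$. We have to modify $A$ so that it annihilates the other $V_j$. By Eq.~\eqref{eq:derivation}, $A$ preserves $\fp_i$. It also preserves the orthogonal decomposition $\fp_i=\fa\oplus\fp_i'$, where $\fa$ is the flat de\,Rham summand and $\fp_i'=R(\ext\fp_i)\fp_i$. On $\fp_i'$ it agrees with some $A'\in R(\ext\fp_i')$, and $A'$ annihilates $\fa$ and all $\fp_j$ with $j\neq i$.

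By Eq.~\eqref{eq:pi}, $\fa$ is the image of $V_i$ under the orthogonal projection. As $AV_i=V_i$, we get $A\fa=\fa$. So $\fa\subset\fe$ by Lemmas~\ref{le:vanishing} and~\ref{le:flat}. Extending $A|\fa$ by zero, we obtain $A''\in\so(\fe)$. Then $A'+A''$ belongs to $\fk$ and restricts to $\bh_x$ on $V$.

For (c)$\Rightarrow$(b) (cf.~\cite[Thm.~3.2]{J2}): Given $x\in W$, choose $A$ as in (c) and put $g_t:=\exp(t(x+A))$. Let $\tau_t$ be the transvections of $M$ along the geodesic with initial velocity $x$. By Eq.~\eqref{eq:psi}, the pair $(g_t(o),\psi_t|V)$ solves the system~\eqref{eq:ODE}, so $\psi_t|V=\Phi_t$. Therefore $g_t\circ f$ and $f\circ\tau_t$ have the same 2-jet at $p$, and they coincide.

As $x$ varies, the $g_t$ generate a connected Lie subgroup $G\subset\Iso(N)$, and the $\tau_t$ generate the transvection group of $M$. The latter group is transitive and induces the parallel displacement along every curve in $M$. Hence $f(M)=G\,o$. The map $f:M\to G\,o$ is a local isometry on a complete manifold, so it is a covering. Thus curves in $f(M)$ lift to $M$, and (b) follows.
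\end{proof}

\paragraph{Proof of Cor.~\ref{co:J3}}
\begin{proof}
By Eq.~\eqref{eq:Gauss}, $R|W$ is a parallel tensor on $M$. So it is invariant under the connected group $\Hol(M)=\Hol(M^1)\times\dots\times\Hol(M^r)$. For $x,y,z\in D^j$, the vector $R(x,y)z\in W$ is thus fixed by $\Hol(M^l)$ for every $l\neq j$. Hence it lies in $D^j$, and $D^j$ is curvature invariant. Since $\Hol(M^j)$ is connected and irreducible on $D^j$, the space $\exp^N(D^j)$ is either flat or locally irreducible.

As $M$ has no Euclidean factor, the types (C) and (T) do not occur. By Thm.~\ref{th:homogeneous}, each of (b) and (c) is equivalent to
\begin{equation}\label{eq:noE}
f\text{ has no factor of type (E).}
\end{equation}

For (a)$\Rightarrow$\eqref{eq:noE}: Each $M_i$ is a product of some of the $M^j$. If $f_i$ is of type (E), these $M^j$ are mapped into the flat $\iota(N_i)$.

For \eqref{eq:noE}$\Rightarrow$(d): By Lemma~\ref{le:inner}, $[\bh_x,\bh_y]\in\fh$ for all $x,y\in W$. So $R^\spl(x,y)\in\fh$ by Eq.~\eqref{eq:Gauss}. By Lemma~\ref{le:equivariance}, $\fl$ normalizes $\fh$. Therefore
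\[
\bh_{R^M(x,y)z}=[R^\spl(x,y),\bh_z]\in\fh\qquad(x,y,z\in W).
\]
The vectors $R^M(x,y)z$ span $W$, because $M$ has no Euclidean factor.

For (d)$\Rightarrow$(c): Every element of $\fh$ is the restriction of an element of $\fk$, by Lemma~\ref{le:equivariance}. So Thm.~\ref{th:homogeneous} applies.

For (d)$\Rightarrow$(e): Suppose that $\exp^N(D^j)$ is flat. Then $R(D^j,D^j)=\{0\}$ by Lemma~\ref{le:vanishing}. Let $x,y,z,w\in D^j$. By (d) and Eq.~\eqref{eq:Gauss}, we have $R^\spl(x,y)=R(\omega)|V$ for some $\omega\in\Lambda$. Hence
\[
\g{R^M(x,y)z}{w}=\g{R(\omega)z}{w}=\g{R(z,w)}{\omega}=0.
\]
So $M^j$ is flat, which is a contradiction.

For (e)$\Rightarrow$(a): If $f(M^j)$ lies in a flat, then $\exp^N(D^j)$ is flat. Its dimension is at least two, so it is not locally irreducible.
\end{proof}

\appendix
\section{Three lemmas on symmetric spaces}
We use the following standard facts \cite{He}. The tangent space $\fp$ is the orthogonal sum of a flat summand and of irreducible summands, and $R$ is the sum of the corresponding curvature tensors. On each summand the curvature operator is semi-definite. If there is no flat summand, then every skew derivation of $R$ belongs to $R(\ext\fp)$.

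\begin{lemma}\label{le:vanishing}
Let $F\subset\fp$ be a subspace and $\omega\in\ext F$. If $R(\omega)F=\{0\}$, then $R(\omega)=0$. The same holds after complexification.
\end{lemma}
\begin{proof}
Let $\pi$ be the projection onto one of the summands. Then $R(\pi\omega)\pi F=\pi R(\omega)F=\{0\}$. Since $\pi\omega\in\ext(\pi F)$, this gives $\g{R(\pi\omega)}{\pi\omega}=0$. By semi-definiteness, $R(\pi\omega)=0$. Now sum over all summands. In the complex case, apply this to the real and the imaginary part of $\omega$.
\end{proof}

\begin{lemma}\label{le:k}
Write the universal covering of $N$ as $E\times N'$, where $E$ is Euclidean and $N'$ has no Euclidean factor. The deck group $\Gamma$ acts on $E$ by translations. Let $\fe$ be the orthogonal complement of these translations in the tangent space of $E$. Then $\fk=\so(\fe)\oplus R(\ext\fp)$.
\end{lemma}
\begin{proof}
The isotropy Lie algebra of $E\times N'$ is $\so(E)\oplus R(\ext\fp)$. The Killing fields of $N$ are the $\Gamma$-invariant Killing fields of $E\times N'$. Since $N$ is symmetric, these include $\fp$ and $[\fp,\fp]=R(\ext\fp)$. In particular, $\Gamma$ commutes with the translations of $E$, so it acts on $E$ by translations. An element of $\so(E)$ is $\Gamma$-invariant if and only if it annihilates the corresponding translation vectors, that is, if and only if it lies in $\so(\fe)$.
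\end{proof}

\begin{lemma}\label{le:flat}
Let $F\subset\fp$ be a subspace with $R(F,F)=\{0\}$. If $A\in\fk$ satisfies $AF\subset F$, then $AF\subset\fe$.
\end{lemma}
\begin{proof}
Write $A=A_0+R(\omega)$ with $A_0\in\so(\fe)$. Let $F'$ be the projection of $F$ to the sum of the non-flat summands. Then $R(\omega)F'\subset F'$ and $R(F',F')=\{0\}$. For $v,w\in F'$ we get $\g{R(\omega)v}{w}=\g{R(v,w)}{\omega}=0$. Hence $R(\omega)F=R(\omega)F'=\{0\}$, and $AF=A_0F\subset\fe$.
\end{proof}

\end{document}
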